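\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\def\A{\mathbb A}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\Ga{\mathbb G_a}\def\P{\mathbb P}
\def\cO{\mathcal O}\def\cD{\mathcal D}\def\cH{\mathcal H}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fp{\mathfrak p}\def\fa{\mathfrak a}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Inv}{Inv}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\hgt}{ht}

\title{A Cone Model for Rational Points of Bounded Height\\ on Unipotent Orbits and Kac--Moody Schubert Varieties}
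\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety over a number field, and suppose that a unipotent group acts on $X$ with a dense orbit. We prove the Batyrev--Manin conjecture for this orbit and every big line bundle. For the anticanonical height we obtain Peyre's constant and equidistribution. No second action on the other side is assumed, so the result applies to all Bott--Samelson resolutions and, through resolution, to all Schubert varieties of symmetrizable Kac--Moody groups. Our model resembles the lightcone embedding of the building, with its radius allowed to record the height. Rational points then form a discrete subset of a cone on which the adelic group acts, and we classify the limits of this subset under dilation. The invariant form on the lightcone makes our bounds uniform over Schubert cells, which lets us count the rational chambers of the whole building.
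\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 11G50; 14G05; 14M15; 20G44; 20E42

\section{Introduction}

Around 1990, Manin and his collaborators proposed that the number of rational points of bounded height on a variety is governed by its geometry \cite{BM,FMT}. For a big line bundle $L$ on a suitable variety $X$, the number of points of height at most $T$ outside an exceptional set should be asymptotic to
\[c\,T^{a}(\log T)^{b-1}.\]
Here $a$ is the least number for which $aL+K_X$ is pseudo-effective, and $b$ is the codimension of the smallest face of the effective cone containing that class. Peyre predicted $c$ for $L=-K_X$ \cite{Pe}, and Batyrev and Tschinkel considered general $L$ \cite{BT}.

Many known cases come from group actions. Franke, Manin and Tschinkel treated flag varieties by means of Eisenstein series \cite{FMT}. Chambert-Loir and Tschinkel treated equivariant compactifications of vector groups \cite{CT1}. Shalika and Tschinkel treated compactifications of an arbitrary unipotent group, assuming that \emph{both} left and right translations extend \cite{ST}. That assumption makes the height bi-invariant under a compact open subgroup, which is what controls the spectral expansion. One-sided actions are harder. For the $ax+b$ group they were studied by Tanimoto and Tschinkel \cite{TT} and by Wang \cite{Wa}. To our knowledge, the one-sided problem for nonabelian unipotent groups has remained open.

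Schubert varieties are natural examples of one-sided actions. Their height zeta functions are the Schubert Eisenstein series of Bump and Choie, who continued them meromorphically for ${\rm GL}_3$ \cite{BC}. Choie and Getz obtained continuations for further families \cite{CG}. In this work we prove the asymptotic formula for every variety with a dense unipotent orbit, without continuing the height zeta function.

We work on a cone that resembles a construction of Carbone, Feingold and Freyn \cite{CFF}. Through the identification $G/B=K/(K\cap B)$ they place the building of a hyperbolic Kac--Moody group $G$ on a surface of fixed radius in the lightcone of the compact real form. The radius is arbitrary, and the embedding is equivariant only for $K$. In our cone all radii occur at once, and we put each rational point at the radius given by its height. The full group then acts, and counting becomes a problem about the dilates of a discrete invariant subset of a cone. Our cone is adelic and is defined for any projective variety. For a single variety we need only the cone and its action. For infinitely many Schubert cells we also need the invariant form of the lightcone.

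Several other ingredients have earlier sources. The comparison of rational points with adelic volumes follows the ergodic approach of \cite{GMO}, and such volumes were computed in \cite{CT2}. Our induction along a central series is modelled on Furstenberg's theorem on compact group extensions \cite{Fu}. The divergence of $\sum 1/p$ is used to prove ergodicity in \cite{Ne}. Summation over the fibres of a fibration is the scheme of \cite{BT}. Sums over Kac--Moody Schubert cells are compared with unipotent integrals in \cite{CGLLM,Ga}.

\subsection{Summary of results}

Let a unipotent group $U$ over a number field $F$ act on a smooth projective variety $X$ with a dense orbit $X^\circ$. Theorem~\ref{main} states that for every big line bundle with an adelic metric,
\[\#\{x\in X^\circ(F)\mid H(x)\le T\}\sim c\,T^a(\log T)^{b-1},\qquad c>0,\]
with the exponents predicted by Batyrev and Manin. For $L=-K_X$, the constant is Peyre's and the points equidistribute with respect to the Tamagawa measure. The main step is Theorem~\ref{rigidity}, a uniqueness theorem for $U(F)$-invariant measures on the cone.

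For the Schubert cell of a Weyl group element $w$, with the height of a dominant weight $\Lambda$, we find
\[a=\max_{\beta>0,\ w\beta<0}\frac{1+\la\rho,\beta^\vee\ra}{\la\Lambda,\beta^\vee\ra},\]
and $b$ is the number of roots attaining the maximum. Theorem~\ref{KM} also sums these formulas over infinitely many cells. For the whole building and $\Lambda=2\rho$, the exponent $b$ is the largest rank of a subdiagram of finite type.

\section{Heights, unipotent groups and Kac--Moody groups}

\subsection{Varieties with a dense unipotent orbit}\label{setup}

Let $F$ be a number field with adele ring $\A$. Let $U$ be a unipotent $F$-group acting with a dense open orbit $X^\circ$ on a smooth, geometrically integral, projective $F$-variety $X$ of dimension $d\ge1$. Galois cohomology of unipotent groups vanishes in characteristic zero. So $X^\circ$ has a rational point $o$, and $U(k)$ is transitive on $X^\circ(k)$ for each field $k\supset F$. Moreover $X^\circ=U/U_o$ is an affine space, and its coordinate form $dx$ is $U$-invariant.

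The complement $D=X\setminus X^\circ$ is a divisor, whose $F$-irreducible components $D_j$ form a basis of $\Pic X$. Every nonzero space of sections contains a $U$-fixed vector, so the $D_j$ generate the effective cone. Write
\[-\operatorname{div}(dx)=\sum_j\kappa_jD_j.\]
Vector fields coming from $\operatorname{Lie}U$ are tangent to $D$. A nonzero wedge product of $d$ of them is a section of $-K_X$ vanishing on $D$. Hence $\kappa_j\ge1$.

Fix a big line bundle $L=\cO(\sum l_jD_j)$. Thus all $l_j\ge1$, and $L$ is $U$-linearized with invariant canonical section $s_L$. The Batyrev--Manin exponents are
\[a=\max_j\kappa_j/l_j,\qquad b=|J|,\qquad\text{where}\quad J=\{j\mid al_j=\kappa_j\}.\]
We call the divisors $D_j$ with $j\in J$ \emph{critical}, and we put $\Theta(T)=T^a(\log T)^{b-1}$.

\begin{Definition}[rigid bundles and additive functions]
We call $L$ \emph{rigid} if each regular function on $X^\circ$ without poles along the critical divisors is constant. Equivalently, $aL+K_X$ has Iitaka dimension zero. A nonzero $F$-homomorphism $\chi\colon U\to\Ga$ that is trivial on $U_o$ defines a function $uo\mapsto\chi(u)$ on $X^\circ$. We call it an \emph{additive function} and denote it by $\chi$ as well.
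\end{Definition}

\begin{Lemma}\label{additive}
$L$ is rigid if and only if every additive function has a pole along a critical divisor.
\end{Lemma}

\begin{proof}
Additive functions are nonconstant, which gives one implication. The regular functions on $X^\circ$ without critical poles form a locally finite $U$-module. If its quotient by the constants is nonzero, that quotient has a nonzero fixed vector $f$. Then $f(ux)-f(x)$ is independent of $x$, and $f-f(o)$ is additive.
\end{proof}

\subsection{Heights and measures}

Our references for this subsection are \cite{CT1,Pe}. Give $L$ an adelic metric, that is, a continuous metric $\|\cdot\|_v$ at each place, induced by an integral model at almost all places. Put
\[H_v=\|s_L\|_v^{-1},\qquad H(x)=\prod_vH_v(x_v)\quad(x\in X^\circ(\A)),\qquad N(T)=\#\{x\in X^\circ(F)\mid H(x)\le T\}.\]
Choose Haar measures on the fields $F_v$ so that each ring of integers $\cO_v$, and $\A/F$, has volume $1$. They define measures $dx_v$ on $X^\circ(F_v)$ and $dx$ on $X^\circ(\A)$. We write $\vol(T)$ for the measure of $\{H\le T\}$. Since $al_j\ge\kappa_j$, the measure
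\[\widetilde\tau_v=H_v^{-a}\,dx_v\]
on $X(F_v)$ is finite. Let $\tau_v$ be its normalization to mass $1$, and let $\tau=\bigotimes\tau_v$ on the compact space $X(\A)=\prod_vX(F_v)$.

Fix a nontrivial character $\psi=\prod\psi_v$ of $\A/F$. We call a finite place $v$ \emph{good} if $\psi_v$ has conductor $\cO_v$ and all the above data come from a smooth projective model over $\cO_v$. This includes the action, the point $o$, the affine coordinates, the divisors of $dx$ and $s_L$, and the metric. Almost all places are good. We write $\fp_v$ for the maximal ideal of $\cO_v$ and $q_v$ for its norm.

\subsection{Kac--Moody groups}\label{KMsetup}

Our references for this subsection are \cite{Kac,Ku,Ma}. Let $\fg$ be a split real symmetrizable Kac--Moody algebra with Cartan subalgebra $\fh$, simple roots $\alpha_1,\dots,\alpha_n$, Weyl group $W$ and Weyl vector $\rho$. Put
\[\Inv(w)=\{\beta>0\mid w\beta<0\},\qquad |w|=\hgt(\rho-w\rho).\]
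Let $(\cdot,\cdot)$ be the standard invariant form and $\omega_0$ the Chevalley involution. For a dominant integral weight $\Lambda$, let $V^\Lambda$ be the irreducible module with highest weight vector $v_\Lambda$. By \cite[Theorem~11.7]{Kac}, $\|Z\|^2=-(Z,\omega_0Z)$ is positive definite on each root space, and the contravariant form on $V^\Lambda$ with $\|v_\Lambda\|=1$ is positive definite. The lattice $V^\Lambda_\Z$ generated from $v_\Lambda$ by divided powers defines $p$-adic norms.

Let $G$ be the simply connected minimal Kac--Moody group, enlarged over $\R$ by $\exp\fh$. Let $B$ be its positive Borel subgroup, $x_\gamma(t)=\exp(te_\gamma)$ its real root groups, and $\dot w$ the standard representative of $w\in W$. Let $K_v\subset G(\Q_v)$ be generated by the copies of ${\rm SO}(2)$ (for $v=\infty$) or ${\rm SL}_2(\Z_p)$ (for $v=p$) belonging to the simple roots. Then $K_v$ preserves the norms, and $G(\Q_v)=K_vB(\Q_v)$.

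The root groups of $\Inv(w^{-1})$ generate a unipotent group $U_w$ over $\Z$. Their product, in any order, identifies $U_w$ with affine space of dimension $\ell(w)$, and Haar measure with the product measure.

\section{The lightcone and the adelic cone}

\subsection{The lightcone embedding and the gradient of the height}

Identify $\fh^*$ with $\fh$ through $(\cdot,\cdot)$. Each point of $G(\R)[v_\Lambda]\subset\P(V^\Lambda)$ has the form $x=[\xi]$ with $\xi=kv_\Lambda$ and $k\in K_\infty$. Put
\[\Psi(x)=\Ad(k)\Lambda\in\fg.\]
Invariance of the two forms gives
\begin{equation}\label{moment}
(Z,\Psi(x))=\la Z\xi,\xi\ra\qquad(Z\in\fg),
\end{equation}
so $\Psi(x)$ depends only on $x$. This is the moment map of Kac and Peterson \cite{KP}. As $\omega_0\Psi(x)=-\Psi(x)$, the vector $\mathbf i\Psi(x)$ lies in the compact real form. In hyperbolic type with $\Lambda$ timelike, it is a point of the building as embedded in the lightcone in \cite{CFF}.

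The map $\Psi$ is equivariant for $K_\infty$. On pairs $(x,r)$ with $r>0$, which we picture as the points $r\,\mathbf i\Psi(x)$, this action extends to $G(\R)$ by
\begin{equation}\label{coneaction}
g\cdot(x,r)=(gx,\ r\|g\xi\|).
\end{equation}
The next proposition bounds the radial speed of this action.

\begin{Proposition}\label{gradient}
There is a constant $C$, depending only on $\fg$ and $\Lambda$, such that for $w\in W$, $y\in B(\R)\dot wB(\R)$ and every positive real root $\gamma$,
\[\Big|\frac d{dt}\log\|x_\gamma(t)yv_\Lambda\|\Big|\le C(1+|w|).\]
\end{Proposition}

\begin{proof}
Since $x_\gamma(t)y$ stays in the same double coset, we may take $t=0$. Let $\xi=yv_\Lambda/\|yv_\Lambda\|$, and decompose $\Psi=\Psi([\xi])=\Psi_0+\sum_\alpha\Psi_\alpha$ along $\fh$ and the root spaces. By \eqref{moment} the derivative is $(e_\gamma,\Psi)$. Its absolute value is at most $\|e_\gamma\|\,\|\Psi_\gamma\|$, and $\|e_\gamma\|$ takes finitely many values.

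The vector $\Psi$ lies on the quadric $(\Psi,\Psi)=(\Lambda,\Lambda)$, and $\Psi_{-\alpha}=-\omega_0\Psi_\alpha$. Therefore
\[2\sum_{\alpha>0}\|\Psi_\alpha\|^2=(\Lambda,\Lambda)-(\Psi_0,\Psi_0).\]
By \eqref{moment}, $\Psi_0=\sum_\mu\|\xi_\mu\|^2\mu$ is a convex combination of weights with $w\Lambda\le\mu\le\Lambda$. Choose $m$ with $m\rho-\Lambda$ dominant. Then $\Lambda-w\Lambda\le m(\rho-w\rho)$, so $\Psi_0=O(1+|w|)$ in the finite-dimensional space $\fh$. The same bound follows for $\|\Psi_\gamma\|$.
\end{proof}

\subsection{The adelic cone of a variety}

We return to the setting of Section~\ref{setup} and define an action resembling \eqref{coneaction}. For $g\in U(F_v)$ and $x\in X(F_v)$, put $\sigma_v(g,x)=\|e\|_v/\|ge\|_v$, where $e$ is any nonzero vector in the fibre $L_x$. This function is continuous and positive. It equals $H_v(gx)/H_v(x)$ on $X^\circ$, and it equals $1$ for $g\in U(\cO_v)$ when $v$ is good. So $\sigma=\prod\sigma_v$ is a continuous cocycle on $U(\A)\times X(\A)$.

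\begin{Definition}[adelic cone]
The \emph{adelic cone} is $\Omega=X(\A)\times\R_{>0}$, with the $U(\A)$-action $g(x,r)=(gx,r\sigma(g,x))$. For $T\ge2$ let
\[\iota_T\colon X^\circ(\A)\to\Omega,\qquad \iota_T(x)=(x,H(x)/T),\]
and define measures on $\Omega$ by
\[M_T=\frac1{\Theta(T)}\sum_{x\in X^\circ(F)}\delta_{\iota_T(x)},\qquad m_T=\frac1{\Theta(T)}(\iota_T)_*dx.\]
\end{Definition}

The map $\iota_T$ is equivariant. Hence $M_T$ is $U(F)$-invariant and $m_T$ is $U(\A)$-invariant. Let $du$ be the invariant probability measure on the compact space $[U]=U(\A)/U(F)$. Unipotent groups have Tamagawa number $1$, so for Borel functions $f\ge0$,
\begin{equation}\label{unfold}
\int_{[U]}\sum_{x\in X^\circ(F)}f(ux)\,du=\int_{X^\circ(\A)}f\,dx.\qquad\text{In particular}\qquad \int_{[U]}u_*M_T\,du=m_T.
\end{equation}
Fix a relatively compact fundamental domain $\cD\subset U(\A)$ for $[U]$, and $C_0$ such that $C_0^{-1}\le\sigma\le C_0$ on $\cD\times X(\A)$.

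\begin{Lemma}\label{compare}
If $E\subset X^\circ(F)$ and $E'\supset\cD E$ is a Borel set, then $\#E\le\vol(E')$. Furthermore
\[\vol(T/C_0)\le N(T)\le\vol(C_0T).\]
\end{Lemma}

\begin{proof}
Apply \eqref{unfold}, integrating over $\cD$. For the indicator function of $E'$ the inner sum is at least $\#E$. This gives the first claim and the upper bound. For the indicator function of $\{H\le T/C_0\}$ the inner sum is at most $N(T)$.
\end{proof}

\section{Measures on the adelic cone}

\subsection{The local structure near the boundary}

Let $F_j$ be the algebraic closure of $F$ in the function field of $D_j$. Let $n_j(v)$ be the number of primes of $F_j$ of residue degree one over $v$. By the Lang--Weil estimate \cite{LW}, any fixed dense open subset of $D_j$ has $n_j(v)q_v^{d-1}+O(q_v^{d-3/2})$ points over the residue field of $v$. The pole of $\zeta_{F_j}$ shows that $\sum_v n_j(v)/q_v=\infty$.

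Let $\mu_v$ be the image of $\widetilde\tau_v$ under $\log H_v$. For an additive function $\chi$ and a good place $v$ put
\[\theta_v(\chi)=\sum_{h}\Big|\int_{H_v=h}\psi_v(\chi(x))\,d\tau_v(x)\Big|\le1,\]
where $h$ runs through the values of $H_v$.

\begin{Proposition}\label{local}
There is $\epsilon>0$ such that the following hold, with $v$ running through good places.
\begin{enumerate}
\item In total variation, $\mu_v=\delta_0+\sum_{j\in J}n_j(v)q_v^{-1}\delta_{l_j\log q_v}+O(q_v^{-1-\epsilon})$.
\item If an additive function $\chi$ has no critical pole, then $\tau_v\{\chi\notin\cO_v\}=O(q_v^{-1-\epsilon})$.
\item If an additive function $\chi$ has a critical pole, then $\sum_v(1-\theta_v(\chi))=\infty$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We may discard finitely many places. Write $q=q_v$, and let $s_j$ be a local equation of $D_j$ on the model. Then $H_v=\prod|s_j|^{-l_j}$. The measure $\widetilde\tau_v$ has density $\prod|s_j|^{al_j-\kappa_j}\le1$ with respect to the standard measure, which gives each residue disc mass $q^{-d}$.

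The set $X^\circ(\cO_v)$ has mass $1$, and $H_v=1$ on it. The discs over singular points of $D$ have total mass $O(q^{-2})$. Those over a noncritical $D_j$ have total mass $O(q^{-1-(al_j-\kappa_j)})$. On a disc over a smooth point of $D$ lying on $D_j$, the function $s_j$ is one of $d$ coordinates identifying the disc with $\fp_v\times\dots\times\fp_v$. So $s_j$ has valuation one except on a fraction $1/q$ of the disc. Together with the Lang--Weil estimate this proves (1).

In (2), $\chi$ is regular away from the noncritical divisors. So it is integral on all discs except those over these divisors, whose mass we have just bounded.

For (3), let $\chi$ have a pole of order $e\ge1$ along $D_j$, with $j\in J$. Near the points of a dense open subset of $D_j$, consisting of smooth points of $D$, we have $\chi=fs_j^{-e}$ with $f$ a unit. Take a residue disc over this subset, and let $E$ be the part where $s_j$ has valuation one. Both $H_v$ and the density are constant on $E$.

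If $e=1$, then $\chi$ is uniformly distributed on $E$ among the nonzero classes of $\fp_v^{-1}/\cO_v$. The mean of $\psi_v(\chi)$ on $E$ is then $-1/(q-1)$.

If $e\ge2$, replace the coordinate $s_j$ by $(1+t)s_j$, with $t\in\fp_v^{e-1}$. This preserves $E$ and its measure, and changes $f$ by an element of $\fp_v^e$. Hence it changes $\chi$ by $-et\chi$ modulo $\cO_v$. For $v\nmid e$, averaging over $t$ shows that the mean of $\psi_v(\chi)$ on $E$ is zero.

These sets $E$ have total $\tau_v$-mass $n_j(v)/q+O(q^{-3/2})$. Using the trivial bound elsewhere, we get $1-\theta_v(\chi)\ge n_j(v)/q-O(q^{-3/2})$. This proves (3).
\end{proof}

\subsection{The limit of the adelic volume}

The first part of the next proposition is of the type proved in \cite{CT2}. We give a short proof, which needs no normal crossings hypothesis and also gives the second part. Let $\zeta^*_{F_j}(1)$ be the residue of $\zeta_{F_j}$ at $1$. Let $\zeta_{F_j,v}$ be the product of its Euler factors over $v$, taken to be $1$ for infinite $v$. Put
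\begin{equation}\label{constant}
c_0=\frac1{a\,(b-1)!}\prod_{j\in J}\frac{\zeta^*_{F_j}(1)}{l_j}\ \prod_v\Big(\widetilde\tau_v(X(F_v))\prod_{j\in J}\zeta_{F_j,v}(1)^{-1}\Big).
\end{equation}
The product converges absolutely by Proposition~\ref{local}(1), so $c_0>0$.

\begin{Proposition}\label{volume}
\begin{enumerate}
\item We have $\vol(T)\sim c_0\Theta(T)$, and $m_T$ converges vaguely to $m=c_0\,\tau\otimes ar^{a-1}dr$. In particular $m$ is $U(\A)$-invariant.
\item There is $C$ such that $\vol\{H\le T,\ x_v\in E\}\le C\tau_v(E)\Theta(T)$ for all places $v$, all Borel sets $E\subset X(F_v)$ and all $T\ge2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\pi$ be the convolution, over $j\in J$, of the measures $\sum_\fa (N\fa)^{-1}\delta_{l_j\log N\fa}$, where $\fa$ runs through the nonzero integral ideals of $F_j$. Put $Q(T)=\int_{t\le\log T}e^{at}d\pi(t)$. This is the summatory function of the Dirichlet series $\prod_{j\in J}\zeta_{F_j}(l_js-\kappa_j+1)$. The series has nonnegative coefficients, and its only pole is at $s=a$ and has order $b$. Delange's Tauberian theorem \cite{De} therefore gives
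\[Q(T)\sim\frac1{a\,(b-1)!}\prod_{j\in J}\frac{\zeta^*_{F_j}(1)}{l_j}\cdot\Theta(T).\]

Let $\eta_v$ be the convolution of $\mu_v$ with the measures $\delta_0-(N\fp)^{-1}\delta_{l_j\log N\fp}$, for $j\in J$ and the primes $\fp$ of $F_j$ over $v$. By Proposition~\ref{local}(1), $\sum_v\|\eta_v-\delta_0\|<\infty$. So the convolution $\eta$ of all the $\eta_v$ is a finite signed measure. Its support is bounded below, since each $H_v$ is bounded away from zero and $H_v\ge1$ at good places.

The image of $H^{-a}dx$ under $\log H$ is the convolution of the $\mu_v$, which is $\eta*\pi$. No convergence question arises here, since only finitely many factors affect a bounded interval. Thus
\[\vol(T)=\int e^{at}Q(Te^{-t})\,d\eta(t).\]
On the support of $\eta$ the integrand is $O(\Theta(T))$, uniformly for $T\ge2$. Dominated convergence gives $\vol(T)\sim c_0\Theta(T)$.

The same argument applies when finitely many $\widetilde\tau_v$ are multiplied by continuous functions $f_v$. For $f=\prod f_v$ and $R>0$, it shows that $\int_{r\le R}f\,dm_T\to c_0R^a\int f\,d\tau$. This proves (1). For (2), restrict $\widetilde\tau_v$ to $E$. The resulting measure $\eta$ has total variation $O(\tau_v(E))$, uniformly in $v$ and $E$, and its support has the same lower bound.
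\end{proof}

\section{Rigidity of invariant measures on $\Omega$}

We first describe the representation of $U(\A)$ on $L^2_0([U])$, the space of functions of mean zero. The argument is Kirillov's usual reduction to a one-dimensional centre.

\begin{Lemma}\label{kirillov}
The space $L^2_0([U])$ is the closed span of countably many closed invariant subspaces $\cH$, for each of which there is a nonzero $F$-homomorphism $\chi\colon U\to\Ga$ with one of the following properties.
\begin{enumerate}
\item[{\rm(A)}] $U(\A)$ acts on $\cH$ by the character $\psi\circ\chi$.
\item[{\rm(B)}] There is an $F$-homomorphism $y\colon\Ga\to U$ such that $y(t)u=\psi(t\chi(u))\,u\,y(t)$ on $\cH$, for all $t\in\A$ and $u\in U(\A)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use induction on $\dim U$. Let $Z$ be the centre of $U$, and decompose the space under the compact group $[Z]$. Its characters are the $\psi\circ\lambda$, for $F$-homomorphisms $\lambda\colon Z\to\Ga$. If $\ker\lambda\ne1$, the corresponding subspace lies in $L^2_0([U/\ker\lambda])$. The induction hypothesis then applies, since one-parameter subgroups lift through the exponential map.

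Otherwise $\lambda$ is an isomorphism. If $U=Z$ we have (A). If not, choose a noncentral element $E$ of the second centre of $\operatorname{Lie}U$, and put $y(t)=\exp(tE)$. The commutator of $y(t)$ and $u$ is the central element $\exp(t(E-\Ad(u)E))$. So (B) holds with $\chi(u)=\lambda(\exp(E-\Ad(u)E))$.
\end{proof}

\begin{Proposition}\label{ergodic}
Suppose that $L$ is rigid. Let $\Phi\colon\Omega\to L^2_0([U])$ be a $U(\A)$-equivariant Borel map with $\|\Phi\|\le1$. Then $\Phi=0$ almost everywhere with respect to $m$.
\end{Proposition}

\begin{proof}
After an orthogonal projection we may assume that $\Phi$ takes values in a space $\cH$ as in Lemma~\ref{kirillov}. Almost every $x$ has $x_v\in X^\circ(F_v)$ for all $v$, and we consider only such points.

In case (B) we use the following notation. For a good place $v$ and $c\in F_v/\cO_v$, let $P_{v,c}$ be the projection onto the subspace where $y(t)$, $t\in\cO_v$, acts by $\psi_v(tc)$. For fixed $v$ these projections are mutually orthogonal, and (B) gives
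\begin{equation}\label{shift}
uP_{v,c}u^{-1}=P_{v,c+\chi(u)}\qquad(u\in U(F_v)).
\end{equation}
For a finite set $S_0$ containing all places that are not good, let $P^{S_0}=\prod_{v\notin S_0}P_{v,0}$. By continuity of the representation, $P^{S_0}\to1$ strongly as $S_0$ increases. So in case (B) it suffices to show that $P^{S_0}\Phi=0$ almost everywhere, for each $S_0$.

Suppose first that $\chi$ is nontrivial on $U_o$. The stabilizer of $x_v$ in $U(F_v)$ fixes $(x,r)$, hence fixes $\Phi(x,r)$, and $\chi$ maps it onto $F_v$. In case (A) this forces $\Phi(x,r)=0$. In case (B), \eqref{shift} shows that the infinitely many orthogonal vectors $P_{v,c}\Phi(x,r)$ have equal norms. So they all vanish.

Now suppose that $\chi$ is trivial on $U_o$. Lemma~\ref{additive} and Proposition~\ref{local}(3) give $\sum_v(1-\theta_v)=\infty$, where $\theta_v=\theta_v(\chi)$. Let $S$ be a finite set of places disjoint from $S_0$. Write $x=(x_S,x^S)$ and $x_S=uo$, with $u\in\prod_{v\in S}U(F_v)$. Since $H_v(o)=1$ at good places, equivariance gives
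\begin{equation}\label{transport}
\Phi(x,r)=u\,\Phi_h,\qquad \Phi_h=\Phi\Big((o,x^S),\ r\prod_{v\in S}h_v^{-1}\Big),\qquad h_v=H_v(x_v).
\end{equation}
We fix $x^S$ and $r$, so that $\Phi_h$ depends only on $h=(h_v)$. We then integrate over $x_S$ with respect to $\tau_S=\bigotimes_{v\in S}\tau_v$.

In case (A), $u$ acts by $\prod_{v\in S}\psi_v(\chi(x_v))$. So \eqref{transport} gives
\[\Big\|\int\Phi\,d\tau_S\Big\|\le\prod_{v\in S}\theta_v.\]
The right side tends to zero as $S$ increases. Hence $\int f\Phi\,dm=0$ for every continuous compactly supported function $f$ of $(x_{S_0},r)$. Since $S_0$ is arbitrary, $\Phi=0$ almost everywhere.

In case (B), write $P_c=\prod_{v\in S}P_{v,c_v}$ for $c=(c_v)$. Then \eqref{shift} and \eqref{transport} give
\[\int\|P_0\Phi\|^2d\tau_S=\sum_{h,c}\|P_{-c}\Phi_h\|^2\prod_{v\in S}\tau_v\{H_v=h_v,\ \chi\equiv c_v\}
\le\prod_{v\in S}\sum_{h_v}\max_{c_v}\tau_v\{H_v=h_v,\ \chi\equiv c_v\}.\]
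If a level set of $H_v$ has mass $t$, and $\chi$ is constant modulo $\cO_v$ on a part of mass $t'$, then the integral of $\psi_v(\chi)$ over the level set has modulus at least $2t'-t$. So the last product is at most $\prod_{v\in S}(1+\theta_v)/2$, which tends to zero as $S$ increases. Since $\|P^{S_0}\Phi\|\le\|P_0\Phi\|$, we conclude that $P^{S_0}\Phi=0$ almost everywhere.
\end{proof}

A limit of counting measures need not give square-integrable functions on $[U]$. The next proof obtains square-integrability one central layer at a time.

\begin{Theorem}[rigidity]\label{rigidity}
Suppose that $L$ is rigid. Let $M$ be a $U(F)$-invariant positive Radon measure on $\Omega$ with $\int_{[U]}u_*M\,du=m$. Then $M=m$.
\end{Theorem}

\begin{proof}
The measure $\nu=\int_{[U]}(u_*M\otimes\delta_u)\,du$ on $\Omega\times[U]$ is invariant under the diagonal action of $U(\A)$, and it projects to $m$. Disintegrate it as $\nu=\int(\delta_z\otimes\nu_z)\,dm(z)$, with probability measures $\nu_z$ on $[U]$. By uniqueness of disintegration, for each $g$ we have $\nu_{gz}=g_*\nu_z$ for almost all $z$.

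For a second countable locally compact group, a Borel map between standard Borel spaces that is equivariant in this sense agrees almost everywhere with a Borel map that is exactly equivariant on an invariant conull set \cite[Proposition~B.5]{Zi}. We take such a version of $z\mapsto\nu_z$.

Let $U=U_0\supset U_1\supset\dots\supset U_k=1$ be the lower central series. We claim that for almost all $z$, the image of $\nu_z$ in $[U/U_i]$ is the invariant probability measure. This is trivial for $i=0$. Suppose it holds for $i$. The set $\Omega_i$ of those $z$ for which it holds is then invariant and conull.

The compact abelian group $[U_i/U_{i+1}]$ acts on $[U/U_{i+1}]$. This action commutes with $U(\A)$ and has quotient $[U/U_i]$. Fix a nontrivial character of the group, and let $\varphi$ be a continuous function on $[U/U_{i+1}]$ transforming by that character. Then $|\varphi|^2$ is a function on $[U/U_i]$. So for $z\in\Omega_i$,
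\[\Big|\int\varphi\,d\nu_z\Big|^2\le\int|\varphi|^2d\nu_z=\|\varphi\|_{L^2}^2.\]
Hence there is a unique vector $\Phi(z)$ in the $L^2$-closure of these functions with $\int\varphi\,d\nu_z=\la\varphi,\Phi(z)\ra$ for all of them. It has norm at most $1$ and mean zero.

Extended by zero outside $\Omega_i$, the map $\Phi$ is Borel and equivariant. By Proposition~\ref{ergodic} it vanishes almost everywhere. There are countably many characters, and their continuous eigenfunctions span a dense subspace of $C([U/U_{i+1}])$. This proves the claim for $i+1$.

For $i=k$ we obtain $\nu=m\otimes du$. Disintegrating over $[U]$ gives $u_*M=m$ for almost all $u$. As $m$ is $U(\A)$-invariant, $M=m$.
\end{proof}

\section{The main counting theorem}

\begin{Theorem}\label{main}
Let $X$ be a smooth, geometrically integral, projective variety of positive dimension over a number field $F$. Suppose that a unipotent $F$-group acts on $X$ with a dense orbit $X^\circ$. Let $L$ be a big line bundle with an adelic metric, let $a$ and $b$ be its Batyrev--Manin exponents, and let $N(T)$ count the points of $X^\circ(F)$ of height at most $T$.
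\begin{enumerate}
\item There is $c>0$ such that $N(T)\sim c\,T^a(\log T)^{b-1}$ as $T\to\infty$.
\item If $L$ is rigid, then $c$ is the constant \eqref{constant}, and these points equidistribute in $X(\A)$ with respect to $\tau$.
\item If $L=-K_X$, then $a=1$, $b=\operatorname{rank}\Pic X$, $c$ is Peyre's constant, and $\tau$ is the normalized Tamagawa measure.
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{singular}
In characteristic zero, a projective variety with an algebraic group action has an equivariant projective resolution that is an isomorphism over the smooth locus \cite[Chapter~3]{Ko}. So part (1) also holds for singular $X$, with $a$ and $b$ computed on such a resolution.
\end{Remark}

\begin{proof}
We treat rigid bundles first and then argue by induction on the dimension.

{\bf Part 1: rigid bundles.} By Lemma~\ref{compare} and Proposition~\ref{volume}, for each $R>0$,
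\begin{equation}\label{tight}
\limsup_{T\to\infty}M_T\{r\le R\}\le c_0(C_0R)^a.
\end{equation}
So every sequence $T\to\infty$ has a subsequence along which $M_T$ converges vaguely. Let $M$ be the limit. It is $U(F)$-invariant. For $f\in C_c(\Omega)$, the integrals $\int f(uz)\,dM_T(z)$ are bounded uniformly in $T$ and $u\in\cD$. Dominated convergence in \eqref{unfold} therefore gives $\int_{[U]}u_*M\,du=m$. By Theorem~\ref{rigidity}, $M=m$.

Thus $M_T\to m$ vaguely. The set $\{r=1\}$ is $m$-null, and \eqref{tight} controls the mass near $r=0$. Hence for $f\in C(X(\A))$,
\[\frac1{\Theta(T)}\sum_{x\in X^\circ(F),\ H(x)\le T}f(x)=\int_{r\le1}f\,dM_T\longrightarrow c_0\int f\,d\tau.\]
This proves (2), and (1) for rigid $L$.

{\bf Part 2: the other bundles.} Suppose that $L$ is not rigid, and that (1) holds in smaller positive dimensions. By Lemma~\ref{additive} there is an additive function $\chi$ without critical poles. For $t\in F$, let $N_t(T)$ be the contribution of the fibre $\chi^{-1}(t)\subset X^\circ$ to $N(T)$.

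This fibre is an orbit of the unipotent group $\ker\chi$, and it is closed in $X^\circ$. Take an equivariant resolution of its closure in $X$. The pull-back of $s_L$ vanishes exactly on the complement of the orbit, so the pull-back of $L$ is big. Unless the fibre is a point, the induction hypothesis gives $N_t(T)\sim c'T^{a'}(\log T)^{b'-1}$ for some $a',b',c'$. Also $N_t(T)\le N(T)=O(\Theta(T))$. In all cases, therefore, $N_t(T)/\Theta(T)$ has a finite limit.

Let $\varepsilon>0$. By Proposition~\ref{local}(2), there are compact sets $E_v\subset F_v$, equal to $\cO_v$ for almost all $v$, such that $\sum_v\tau_v\{\chi\notin E_v\}<\varepsilon$. Put $E=\prod E_v$. The set $E-\chi(\cD)$ is relatively compact in $\A$, so it meets $F$ in a finite set $I$.

If $x\in X^\circ(F)$ and $\chi(x)\notin I$, then $\chi(ux)=\chi(u)+\chi(x)\notin E$ for all $u\in\cD$. Lemma~\ref{compare} and Proposition~\ref{volume}(2) now give
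\[\sum_{t\notin I}N_t(T)\le\vol\{H\le C_0T,\ \chi\notin E\}\le C\varepsilon\,\Theta(C_0T).\]
So the upper and lower limits of $N(T)/\Theta(T)$ differ by $O(\varepsilon)$, and the limit exists. It is positive by the lower bound in Lemma~\ref{compare}. This proves (1).

{\bf Part 3: the anticanonical bundle.} If $l_j=\kappa_j$ for all $j$, then $a=1$, all boundary divisors are critical, and $L$ is rigid. The measures $\widetilde\tau_v$ are Peyre's local measures. The Galois module $\Pic X_{\overline F}$ is the permutation module on the geometric components of $D$. So its first cohomology vanishes, and its Artin $L$-function is $\prod\zeta_{F_j}$. Since $X$ is rational over $F$, the set $X(F)$ is dense in $X(\A)$. Finally, the effective cone is generated by the basis $(D_j)$, so its characteristic function takes the value $\prod\kappa_j^{-1}$ at $-K_X$. With these identifications, \eqref{constant} is the constant of \cite{Pe}.
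\end{proof}

\section{Special results for the building of a Kac--Moody group}

We use the notation of Section~\ref{KMsetup}, with $F=\Q$. Fix a dominant integral weight $\Lambda$, and $Y\in\fh$ with all $\alpha_i(Y)>0$. For $x\in G(\Q)[v_\Lambda]$, represented by a primitive vector $\xi\in V^\Lambda_\Z$, define
\[H(x)=\|e^{-Y}\xi\|.\]
The factor $e^{-Y}$ is needed in infinite type, since all the vectors $\dot wv_\Lambda$ have norm $1$.

For a positive real root $\beta$, put $l_\beta=\la\Lambda,\beta^\vee\ra$ and $\kappa_\beta=1+\la\rho,\beta^\vee\ra$. Let $W^\Lambda$ be the set of $w\in W$ such that $l_\beta>0$ for all $\beta\in\Inv(w)$. The set $G(\Q)[v_\Lambda]$ is the disjoint union of the cells $U_w(\Q)\dot w[v_\Lambda]$ for $w\in W^\Lambda$, and $U_w$ acts freely on its cell. For regular $\Lambda$, this is the set of chambers of the positive building over $\Q$.

Let $N_w(T)$ count the points of height at most $T$ in the cell of $w$. For $w\ne1$ put
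\[a_w=\max_{\beta\in\Inv(w)}\kappa_\beta/l_\beta,\qquad b_w=\#\{\beta\in\Inv(w)\mid\kappa_\beta=a_wl_\beta\}.\]

\begin{Theorem}\label{KM}
\begin{enumerate}
\item For $1\ne w\in W^\Lambda$ there is $c_w>0$ such that $N_w(T)\sim c_wT^{a_w}(\log T)^{b_w-1}$.
\item Let $\Sigma\subset W^\Lambda\setminus\{1\}$ be a possibly infinite set on which $(a_w,b_w)$ attains a lexicographic maximum $(a,b)$. Suppose that $\lambda=a\Lambda-\rho$ lies in the interior of the Tits cone. Then
\[\sum_{w\in\Sigma}N_w(T)\sim c\,T^a(\log T)^{b-1},\qquad c=\sum_{w\in\Sigma,\ (a_w,b_w)=(a,b)}c_w<\infty.\]
\end{enumerate}
\end{Theorem}

\begin{proof}
{\it Proof of {\rm(1)}:} The Schubert variety is the closure of the orbit $U_w\dot w[v_\Lambda]$ in the projective space of the finite-dimensional $U_w$-module $\bigoplus_{\mu\ge w\Lambda}V^\Lambda_\mu$. Our height comes from an adelic metric on $\cO(1)$, whose invariant section is the coordinate along $\dot wv_\Lambda$. On $U_w(\A)$ it is
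\[H(u)=\|e^{-Y}u_\infty\dot wv_\Lambda\|\prod_p\|u_p\dot wv_\Lambda\|_p.\]
Let $\vol_w(T)$ be the measure of $\{H\le T\}$ in $U_w(\A)$. By Theorem~\ref{main}, Remark~\ref{singular} and Proposition~\ref{volume}, both $N_w(T)$ and $\vol_w(T)$ have asymptotic formulas of the stated shape, with the same exponents.

For $t\in\A$ put $H_0(t)=\prod_v\|(t_v,1)\|_v\ge1$, using the Euclidean norm at $\infty$ and the maximum norm elsewhere. For $z>1$ put
\[\mathbf c(z)=\int_\A H_0(t)^{-1-z}dt=\frac{\sqrt\pi\,\Gamma(z/2)\,\zeta(z)}{\Gamma((z+1)/2)\,\zeta(z+1)}.\]
This function is decreasing and has a simple pole at $1$. Proposition~\ref{GK} gives, for $s>a_w$,
\begin{equation}\label{laplace}
\int_{U_w(\A)}H(u)^{-s}du=e^{\la sw\Lambda+\rho-w\rho,Y\ra}\prod_{\beta\in\Inv(w)}\mathbf c(sl_\beta-\kappa_\beta+1).
\end{equation}
The right side has a pole of order $b_w$ at $a_w$. This identifies the exponents.

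{\it Proof of {\rm(2)}:} All constants below are independent of $w\in\Sigma$ and $T\ge2$. Write $\ell=\ell(w)$ and $\delta=1/(\ell(1+|w|))$. Order $\Inv(w^{-1})$ by height, and let
\[\cD_\delta=\prod_\gamma x_\gamma([0,\delta))\times\prod_pU_w(\Z_p).\]
This set has measure $\delta^\ell$ and lies in the fundamental domain $\cD_1$ for $[U_w]$. Conjugation by $e^{-Y}$ contracts each real root parameter. Applying Proposition~\ref{gradient} $\ell$ times, we get $H(gu)\le C_1H(u)$ for $g\in\cD_\delta$ and $u\in U_w(\A)$. Restricting the integral in \eqref{unfold} to $\cD_\delta$ gives
\begin{equation}\label{box}
N_w(T)\le\delta^{-\ell}\vol_w(C_1T).
\end{equation}

By \eqref{laplace} and uniqueness of Laplace transforms,
\[\vol_w(T)=e^{\la\rho-w\rho,Y\ra}\int\prod_\beta H_0(t_\beta)^{\kappa_\beta-2}dt_\beta,\qquad\text{over}\quad\prod_\beta H_0(t_\beta)^{l_\beta}\le Te^{\la w\Lambda,Y\ra}.\]
For $\beta\in\Inv(w)$ we have $\la\lambda,\beta^\vee\ra=al_\beta-\kappa_\beta+1\ge1$. Equality holds for at most $b$ of these roots, which we call critical. Write $\lambda=\varepsilon\rho+\lambda'$, with $\varepsilon>0$ and $\lambda'$ in the Tits cone. Then $\lambda'$ is negative on only finitely many positive coroots, and $\la w\lambda',Y\ra$ is bounded above. So only finitely many positive real roots satisfy $\la\lambda,\beta^\vee\ra\le2$, and
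\[\la w\lambda,Y\ra\le C-\varepsilon'|w|\qquad\text{for some }\varepsilon'>0.\]

The set $\{H_0\le R\}$ has measure $O(R^2)$, by Proposition~\ref{volume} for $\P^1$. By dyadic decomposition, the integral over the critical variables, subject to $\prod H_0(t_\beta)^{l_\beta}\le R$, is $O(R^a(1+\log^+R)^{b-1})$. This also holds if there are no critical variables. We use it with
\[R=Te^{\la w\Lambda,Y\ra}\prod_{\beta\text{ not critical}}H_0(t_\beta)^{-l_\beta}\le Te^{\la\Lambda,Y\ra}.\]
Each remaining variable then contributes $\mathbf c(\la\lambda,\beta^\vee\ra)$, which is bounded because its argument is bounded away from $1$. With \eqref{box} this gives
\[N_w(T)\le(C_2/\delta)^{\ell}\,e^{-\varepsilon'|w|}\,T^a(\log T)^{b-1}.\]

There are at most $(k+1)^n$ nonnegative integral combinations of simple roots of height at most $k$. Now $\rho-w\rho$ determines $w$ and is a sum of $\ell$ distinct positive roots. So at most $(k+1)^n$ elements $w$ have $|w|\le k$, and $\ell\le(k+1)^n+|w|/k$ for all $k\ge1$. Hence $\ell=O(|w|^{n/(n+1)})$ and $(C_2/\delta)^\ell=e^{o(|w|)}$. The last bound is therefore summable over $w$, and (2) follows from (1) by dominated convergence.
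\end{proof}

\begin{Remark}
The Schubert divisor in the Grassmannian of planes in $\Q^4$ is the cone $x_0x_1=x_2x_3$ in $\P^4$. Its inversion set is $\{\alpha_2,\alpha_1+\alpha_2,\alpha_2+\alpha_3\}$. All $l_\beta$ equal $1$, and the $\kappa_\beta$ are $2,3,3$. So we recover the familiar growth $T^3\log T$.
\end{Remark}

\begin{Corollary}
Let $\Lambda$ be regular, and let $l=\min_i\la\Lambda,\alpha_i^\vee\ra$. Let $b$ be the largest size of a subset of $\{i\mid\la\Lambda,\alpha_i^\vee\ra=l\}$ of finite type. Then the number of rational chambers of height at most $T$ is asymptotic to $c\,T^{2/l}(\log T)^{b-1}$ for some $c>0$.
\end{Corollary}

\begin{proof}
The weight $\lambda=(2/l)\Lambda-\rho$ is strictly dominant. It satisfies $\la\lambda,\beta^\vee\ra\ge1$ for all positive real roots, with equality exactly for the simple roots with $l_\beta=l$. The simple roots in an inversion set form a subset of finite type. Each such subset occurs, for the longest element of the corresponding finite Weyl group. Now apply Theorem~\ref{KM}(2) with $\Sigma=W\setminus\{1\}$.
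\end{proof}

For $E_{10}$ and $\Lambda=2\rho$ the growth is $T(\log T)^8$. Formal use of the finite-dimensional formula would predict $T(\log T)^9$.

\section{Conclusion and further directions}

On the adelic cone, the counting problem separates into two steps. The average of the counting measure over $[U]$ is a volume, and Theorem~\ref{rigidity} recovers the limit of the counting measure from that average. Only the action on one side enters either step.

Our argument gives no error term. In the cases covered by \cite{CT1,FMT,ST}, those papers also continue the height zeta function past its first pole, and in that respect they say more. For the same reason we do not prove the conjecture of Bump and Choie on the continuation of Schubert Eisenstein series.

A natural next case is that of a solvable group with a dense orbit, which includes spherical varieties. The cone and the averaging over the unipotent radical still make sense there. The average becomes a sum over the rational points of a torus, however, and the cancellation in Proposition~\ref{local}(3) would be needed within individual unipotent orbits. We leave this case open.

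\appendix
\section{The Gindikin--Karpelevich formula on a Schubert cell}

The following formula is well known; see \cite{CGLLM} for its use in Kac--Moody groups. We include the rank one reduction because we need weights that are not dominant. For $\lambda\in\fh^*$, define $f_\lambda$ on $G(\Q_v)$ by $f_\lambda(kb)=|b|_v^{-\lambda-\rho}$, for $k\in K_v$ and $b\in B(\Q_v)$. It is well defined because $f_{s\Lambda-\rho}(y)=\|yv_\Lambda\|_v^{-s}$ and the dominant integral weights span $\fh^*$. For $z>0$ put $\mathbf c_v(z)=\int_{\Q_v}\|(t,1)\|_v^{-1-z}dt$.

\begin{Proposition}\label{GK}
If $\la\lambda,\beta^\vee\ra>0$ for all $\beta\in\Inv(w)$, then for $y\in G(\Q_v)$,
\[\int_{U_w(\Q_v)}f_\lambda(yu\dot w)\,du=f_{w\lambda}(y)\prod_{\beta\in\Inv(w)}\mathbf c_v(\la\lambda,\beta^\vee\ra).\]
\end{Proposition}

\begin{proof}
First let $w=s$ be the reflection in a simple root $\alpha$, and put $z=\la\lambda,\alpha^\vee\ra$. The chambers $x_\alpha(t)\dot sB$ share a panel with $B$. The compact subgroup of the corresponding ${\rm SL}_2$ rotates each of them to $B$, and a $2\times2$ calculation gives $f_\lambda(x_\alpha(t)\dot s)=\|(t,1)\|_v^{-1-z}$.

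Both sides of the formula are left $K_v$-invariant. So we may take $y=hx_\alpha(t_0)u'$, with $h$ in the torus and $u'$ in the unipotent radical of the parabolic subgroup of $\alpha$. That radical is normalized by ${\rm SL}_2$, so $u'$ drops out, and $t_0$ disappears on translating the variable. The left side becomes
\[|h|_v^{-s(\lambda+\rho)}\int\|(h^\alpha t,1)\|_v^{-1-z}dt=|h|_v^{-s\lambda-\rho}\,\mathbf c_v(z),\]
as required.

In general write $w=sw'$ with $\ell(w')<\ell(w)$. Then $U_w\dot w=x_\alpha(\Q_v)\dot s\,U_{w'}\dot w'$, compatibly with the measures, and $\Inv(w)=\Inv(w')\cup\{w'^{-1}\alpha\}$. Integrate over $U_{w'}$ by induction, and apply the first case to $w'\lambda$.
\end{proof}

\end{document}
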